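\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.25in]{geometry}
\usepackage{amssymb}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\gmu}{\boldsymbol{\mu}}
\newcommand{\gSL}{\operatorname{\mathbf{SL}}}
\newcommand{\gPGL}{\operatorname{\mathbf{PGL}}}
\newcommand{\gSpin}{\operatorname{\mathbf{Spin}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\ev}{\mathrm{ev}}

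\title[Unramified cohomology of classifying spaces]
{Unramified cohomology of classifying spaces of semisimple groups and invariants of degree $6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite abelian group embeds in the degree $6$ unramified cohomology of the classifying space of a connected semisimple complex group, and likewise in every even degree greater than $6$. In particular, Noether's problem for connected groups over $\C$ has a negative answer, and every prime power occurs as the order of an obstruction in one fixed degree. For an odd prime $p$, a class of order $p$ already appears for a central quotient of a power of $\gSL_{p}$. For these groups we also show that $6$ is the least degree of a nonzero unramified polynomial in the invariants of degree $2$.
\end{abstract}

\maketitle

\section{Introduction}

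Let $G$ be a linear algebraic group over $\C$ and let $W$ be a generically free representation of $G$. Up to stable isomorphism, the field $\C(BG):=\C(W)^{G}$ depends only on $G$. Noether's problem asks whether this field is stably rational, or at least retract rational. The standard obstruction is the \emph{unramified cohomology}
\[H^{m}_{\nr}(BG)\subseteq H^{m}(\C(BG),\Q/\Z)\]
of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. It consists of the classes with trivial residue at every discrete valuation of $\C(BG)$ over $\C$, and it vanishes for $m>0$ if $BG$ is retract rational. See \cite{CTS} and \cite{Mer17} for surveys.

For finite groups, Saltman \cite{Sal} found nonzero unramified classes of degree $2$, and Peyre \cite{Pey08} found such classes of degree $3$. Counterexamples among infinitesimal group schemes in positive characteristic were recently given in \cite{Inf}.

For connected groups over $\C$ the question is discussed as an open problem in \cite{CTS}, \cite{Mer17} and \cite{Baek}, and the published computations known to us are all vanishing theorems. Bogomolov \cite{Bog} proved that $H^{2}_{\nr}(BG)=0$. The group $H^{3}_{\nr}(BG)$ is trivial for simply connected $G$ by Merkurjev \cite{Mer02} and Garibaldi \cite{Gar}. Merkurjev \cite{Mer16} showed that it has no odd torsion for any reductive $G$. By work of Merkurjev and Baek it is trivial for semisimple groups of homogeneous Dynkin type; see \cite{Baek} and the references there.

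In the present paper we show that in degree $6$ there is no restriction on either the primes or the orders that occur. Our main result is the following.

\begin{theorem*}
Let $d\geq 3$ be an integer.
\begin{enumerate}
\item Let $p$ be a prime and let $e\geq 1$, with $e\geq 22$ if $p=2$. There are an integer $N$ and a central subgroup $\gmu\subseteq(\gSL_{p^{e}})^{N}$ such that, for $G=(\gSL_{p^{e}})^{N}/\gmu$, the group $H^{2d}_{\nr}(BG)$ contains an element of order
\[
\begin{cases}
p^{\lceil e/3\rceil} & \text{ if } p \text{ is odd},\\
2^{\lceil e/3\rceil-7} & \text{ if } p=2.
\end{cases}
\]
\item Every finite abelian group embeds in $H^{2d}_{\nr}(BG)$ for some connected semisimple group $G$ of type $A$.
\end{enumerate}
\end{theorem*}

A torsor under $G=(\gSL_{n})^{N}/\gmu$ yields central simple algebras $A_{1},\ldots,A_{N}$ of degree $n$ whose Brauer classes satisfy the linear relations prescribed by $\gmu$. Our invariant is a multiple of $[A_{1}]\cup\cdots\cup[A_{d}]$. This product has no residue at a valuation where $A_{1},\ldots,A_{d}$ are unramified. The remaining algebras are there to control the residue when some $A_{i}$ with $i\leq d$ is ramified: they force the K\"ahler differential of the product to be divisible by $[A_{i}]$, up to a fixed power of $2$.

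The main task is to satisfy these $d$ divisibility conditions without killing the product. For a single $i$ we realize the condition on a class of degree $3$, whose order is controlled by Peyre's description of negligible classes through codimension $2$ cycles. We then use Rost's norm varieties to identify the $d$ resulting classes with one multiple of the product. The idea of making a class unramified by giving it several descriptions is due to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, and norm varieties were applied to rationality questions by Asok \cite{Asok}.

The method has limits. The integer $N$ comes from a finiteness argument and is not explicit. Our groups are not simple, so we prove nothing about $\gPGL_{n}$ or $\gSpin_{n}$. We also do not determine the unramified cohomology in degrees $4$ and $5$; Proposition \ref{degfour} is only a partial result in degree $4$.

Section \ref{secthree} constructs the class of degree $3$. Section \ref{secglue} shows how to identify classes of equal degree, and Section \ref{secdiff} combines the two constructions. In Section \ref{secres} we define the groups and bound the residues of their invariants. The theorem is proved in Section \ref{secproof}, and the last section treats degree $4$.

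\subsection*{Conventions}
Unless stated otherwise, fields contain $\C$. We fix a prime power $n=p^{e}$, identify $\gmu_{n}$ with $\Z/n$, and write $H^{m}(K)=H^{m}(K,\Z/n)$. Cup products are often written by juxtaposition. The class of $a\in K^{\times}$ in $H^{1}(K)$ is $(a)$, and a \emph{symbol} is a product $(a_{1},\ldots,a_{m})=(a_{1})\cdots(a_{m})$. Note that $(a,a)=(a,-1)=0$. We use the following standard facts.

\smallskip
(a) By the norm residue theorem \cite{Voe}, $H^{*}(K)=K^{M}_{*}(K)/n$. As $K$ contains all roots of unity, it follows that $H^{m}(K)\to H^{m}(K,\Q/\Z)$ is injective. It also follows that multiplication by $n/p$ identifies $H^{m}(K)/p=H^{m}(K,\Z/p)$ with the $p$-torsion subgroup of $H^{m}(K)$.

\smallskip
(b) Let $K$ have a discrete valuation over $\C$, with residue field $\kappa$ and uniformizer $\pi$. Over the completion, each $\alpha\in H^{*}(K)$ is uniquely of the form
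\[\alpha=\spe_{\pi}(\alpha)+(\pi)\,\partial\alpha,\qquad \spe_{\pi}(\alpha),\ \partial\alpha\in H^{*}(\kappa).\]
The map $\spe_{\pi}$ is a ring homomorphism, and for classes of even degree
\begin{equation}\label{leibniz}
\partial(\alpha\beta)=\spe_{\pi}(\alpha)\,\partial\beta+\spe_{\pi}(\beta)\,\partial\alpha .
\end{equation}
By iteration, for independent variables $t_{1},\ldots,t_{k}$ the natural map
\begin{equation}\label{variables}
\bigoplus_{I\subseteq\{1,\ldots,k\}}H^{m-|I|}(K)\longrightarrow H^{m}(K(t_{1},\ldots,t_{k})),\qquad (\alpha_{I})\mapsto\sum_{I}\alpha_{I}\prod_{i\in I}(t_{i}),
\end{equation}
is injective.

\smallskip
(c) A cohomological invariant of $G$ is determined by its value on the generic torsor over $\C(BG)$ \cite[Part I, Theorem 12.3]{GMS}. This value is unramified if and only if all values of the invariant are unramified \cite[\S 4]{Mer16}.

\section{A class of degree $3$}\label{secthree}

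In this section we show that prescribed quadratic relations in Galois cohomology have no unexpected consequences in degree $3$, up to a bounded power of $2$. We rely on the following result of Peyre \cite[Corollaries 3.1.3 and 3.1.9]{Pey99}. For a finite group $\Gamma$, the kernel of
\[H^{4}(\Gamma,\Z)=H^{3}(\Gamma,\Q/\Z)\longrightarrow H^{3}(\C(B\Gamma),\Q/\Z)\]
is the image of $\CH^{2}(B\Gamma)$, and it is generated by second Chern classes of virtual complex representations of $\Gamma$. Elements of this kernel are called \emph{negligible}.

Let $V$ be a free $\Z/n$-module of finite rank and let $U=\Hom(V,\Z/n)$. Let $r_{1},\ldots,r_{k}$ be a basis of a free direct summand $R\subseteq\Lambda^{2}V$. We view $v\wedge v'$ as the alternating form $(u,u')\mapsto v(u)v'(u')-v'(u)v(u')$ on $U$. Put $Z=(\Z/n)^{k}$ and let $\Gamma$ be the set $U\times Z$ with the group law
\begin{equation}\label{gamma}
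(u,z)(u',z')=\big(u+u',\ z+z'+(r_{i}(u,u'))_{i}\big).
\end{equation}
The subgroup $Z$ is central and $[\Gamma,\Gamma]=2Z$. Elements of $V$ are characters of $\Gamma$, so we get a ring homomorphism $\Lambda^{*}V\to H^{*}(\C(B\Gamma))$. For $n$ an odd prime, the next statement is essentially contained in \cite{Pey08}.

\begin{proposition}\label{realize}
The map $\Lambda^{*}V\to H^{*}(\C(B\Gamma))$ kills $2R$. If it kills $y\in\Lambda^{3}V$, then $16y\in R\wedge V$.
\end{proposition}

\begin{proof}
As a $2$-cocycle on $U$, the form $v\wedge v'$ represents $v\cup v'-v'\cup v=2\,v\cup v'$. By (\ref{gamma}), each cocycle $r_{i}$ becomes a coboundary on $\Gamma$. This proves the first assertion.

Let $\sigma$ be the automorphism $(u,z)\mapsto(-u,z)$ of $\Gamma$. We claim that $4(\sigma-1)$ kills every negligible class. Let $P\subseteq H^{4}(\Gamma,\Z)$ be generated by the products $aa'$ with $a,a'\in H^{2}(\Gamma,\Z)=\Hom(\Gamma,\Q/\Z)$. The character $2a$ factors through $U$, so $2(\sigma a+a)=0$. The identity
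\[\sigma(aa')-aa'=(\sigma a+a)\,\sigma a'-a\,(\sigma a'+a')\]
then gives $2(\sigma-1)P=0$.

Let $\rho$ be an irreducible representation of $\Gamma$. The group $Z$ acts on $\rho$ and $\sigma^{*}\rho$ by the same character, so $\rho^{\vee}\otimes\sigma^{*}\rho$ is a representation of $U$ and contains a character $\psi$. Thus $\sigma^{*}\rho\simeq\rho\otimes\psi$, and $\epsilon:=(\sigma-1)c_{2}(\rho)$ lies in $P$. Since $(\sigma-1)\epsilon=-2\epsilon$, we get $4\epsilon=0$. The claim now follows from Peyre's result and the Whitney formula.

Write $y$ in terms of a basis of $V$, and let $\tilde y\in H^{3}(U,\Q/\Z)$ be the image of the corresponding sum of triple cup products. Then $\sigma\tilde y=-\tilde y$, and the inflation of $\tilde y$ to $\Gamma$ is negligible. By the claim, $8\tilde y$ belongs to the kernel $J$ of the inflation $H^{3}(U,\Q/\Z)\to H^{3}(\Gamma,\Q/\Z)$.

Consider the Hochschild-Serre spectral sequence
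\[E_{2}^{a,b}=H^{a}(U,H^{b}(Z,\Q/\Z))\Longrightarrow H^{a+b}(\Gamma,\Q/\Z).\]
The group $J$ contains $I=d_{2}(E_{2}^{1,1})$, and $J/I$ is a quotient of $E_{3}^{0,2}\subseteq H^{2}(Z,\Q/\Z)$. As $\sigma$ acts trivially on $Z$, it acts trivially on $J/I$. Hence $16\tilde y\in I$.

We have $E_{2}^{1,1}=V\otimes\Hom(Z,\Z/n)$. Comparison with the spectral sequence for $\Z/n$-coefficients shows that $I$ is generated by the cup products of elements of $V$ with the classes of the cocycles $r_{i}$. Now pull back along $\Z^{m}\to U=(\Z/n)^{m}$. The group $H^{3}(\Z^{m},\Z/n)=\Lambda^{3}V$ injects into $H^{3}(\Z^{m},\Q/\Z)$. The class $\tilde y$ maps to $y$, and $I$ maps into $R\wedge V$. Therefore $16y\in R\wedge V$.
\end{proof}

From now until Section \ref{secfour}, $V$ has basis $x_{0},\ldots,x_{6}$ and we omit the wedge signs. Let $s=x_{1}x_{2}$ and let
\[f=x_{0}x_{1}x_{2}+x_{0}x_{3}x_{4}+x_{0}x_{5}x_{6}+x_{1}x_{3}x_{5}-x_{1}x_{4}x_{6}-x_{2}x_{3}x_{6}-x_{2}x_{4}x_{5}\]
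be the usual trivector of type $G_{2}$. Its terms are indexed by the lines of the Fano plane. Let $f_{i}\in\Lambda^{2}V$ be the left derivative of $f$ with respect to $x_{i}$. Put $r_{0}=f_{0}-3s$ and $r_{i}=f_{i}$ for $1\leq i\leq 6$, that is,
\begin{align*}
r_{0}&=-2x_{1}x_{2}+x_{3}x_{4}+x_{5}x_{6}, & &\\
r_{1}&=-x_{0}x_{2}+x_{3}x_{5}-x_{4}x_{6}, & r_{2}&=x_{0}x_{1}-x_{3}x_{6}-x_{4}x_{5},\\
r_{3}&=-x_{0}x_{4}-x_{1}x_{5}+x_{2}x_{6}, & r_{4}&=x_{0}x_{3}+x_{1}x_{6}+x_{2}x_{5},\\
r_{5}&=-x_{0}x_{6}+x_{1}x_{3}-x_{2}x_{4}, & r_{6}&=x_{0}x_{5}-x_{1}x_{4}-x_{2}x_{3}.
\end{align*}
These elements involve disjoint sets of monomials and each has a coefficient $\pm1$. So they form a basis of a direct summand $R\subseteq\Lambda^{2}V$. Let $\Gamma$ be the associated group (\ref{gamma}). A direct computation gives
\begin{equation}\label{fs}
f=x_{0}s+x_{0}r_{0}+x_{1}r_{1}+x_{2}r_{2}.
\end{equation}

\begin{lemma}\label{trivector}
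\begin{enumerate}
\item If $k\in\Z/n$ and $kf$ vanishes in $H^{3}(\C(B\Gamma))$, then $32k=0$.
\item There is a subgroup $(\Z/n)^{2}\subseteq\Gamma$ on which $x_{1}$ and $x_{2}$ restrict to the two coordinate characters.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Define $w\colon\Lambda^{3}V\to\Z/n$ as follows. It takes the value $-2$ on each of the three terms of $f$ that contain $x_{0}$. It takes the value $1$ on each of the other four terms, signs included. It vanishes on all monomials not indexed by a line.

Two points lie on a unique line, so $w(x_{j}r_{i})=0$ for $j\neq i$. For $i\geq1$, the element $x_{i}r_{i}$ is the sum of the terms of $f$ containing $x_{i}$, so $w(x_{i}r_{i})=-2+1+1=0$. Finally $w(x_{0}r_{0})=4-2-2=0$. Thus $w(R\wedge V)=0$, whereas $w(f)=-2$. By Proposition \ref{realize}, $0=w(16kf)=-32k$.

(2) All the $r_{i}$ vanish under the substitution
\[x_{0}=0,\qquad x_{1}=x_{3}=x_{5},\qquad x_{2}=x_{4}=x_{6}.\]
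So, if $U'\subseteq U$ is defined by these equations, then $U'\times\{0\}$ is a subgroup of $\Gamma$ with the required property.
\end{proof}

\section{Identification of classes of the same degree}\label{secglue}

Fix $m\geq2$. Every nonzero symbol $g\in H^{m}(K,\Z/p)$ has a \emph{norm variety} $X$, constructed by Rost \cite{SJ}, \cite{HW}. It is smooth, projective and geometrically irreducible, and it has the following properties.
\begin{itemize}
\item[(N1)] Every field extension of $K$ that splits $g$ has a finite extension of degree prime to $p$ over which $X$ has a point.
\item[(N2)] The kernel of $H^{m}(K,\Z/p)\to H^{m}(K(X),\Z/p)$ is generated by $g$.
\end{itemize}
Property (N1) is part of the definition. For (N2) see \cite[Theorem 2.1]{OVV} if $p=2$ and \cite[Theorem 0.1]{WZ} if $p$ is odd.

We consider pairs $(K,\lambda)$, where $\lambda\colon H^{m}(K)\to\Z/n$ is a homomorphism. An \emph{extension} of $(K,\lambda)$ is a pair $(K',\lambda')$ with $K'/K$ finitely generated and $\lambda'(y_{K'})=\lambda(y)$ for all $y\in H^{m}(K)$. Since $\Z/n$ is an injective module over itself, $\lambda$ extends to $K'$ as soon as it vanishes on the kernel of $H^{m}(K)\to H^{m}(K')$. We keep the letter $\lambda$ for its extensions.

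\begin{proposition}\label{glue}
If $y\in H^{m}(K)$ and $\lambda(y)=0$, then $y$ vanishes in some extension of $(K,\lambda)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a symbol $g$ with $p\mid\lambda(g)$ becomes divisible by $p$ in some extension.} We may assume that $g$ is nonzero modulo $p$. Let $X$ be a norm variety of its reduction, and let $J$ be the kernel of $H^{m}(K)\to H^{m}(K(X))$. The reduction of $g$ is split by an extension of degree $p$. So, by (N1), $X$ has a point over an extension $K'/K$ of degree $pk$ with $k$ prime to $p$. By specialization $J$ dies over $K'$, and hence $pJ=0$. By (a) and (N2), $J$ is generated by $(n/p)g$. Thus $\lambda(J)=0$, and $\lambda$ extends to $K(X)$.

\smallskip
\emph{Step 2: if $g,g'$ are symbols and $\lambda(g)=\lambda(g')$ is a unit, then $g-g'$ becomes divisible by $p$ in some extension.} Write $g=(a_{1},\ldots,a_{m})$ and $g'=(b_{1},\ldots,b_{m})$. Over the rational function field $K(z_{1},\ldots,z_{m})$ put
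\[c_{l}=(z_{1},\ldots,z_{l},a_{l+1},\ldots,a_{m}),\qquad c_{m+l}=(b_{1},\ldots,b_{l},z_{l+1},\ldots,z_{m})\]
for $0\leq l\leq m$. Then $c_{0}=g$ and $c_{2m}=g'$. The classes $c_{1},\ldots,c_{2m-1}$ lie in summands of (\ref{variables}) indexed by distinct nonempty sets. They have order $n$, because $g$ and $g'$ do. Hence we can extend $\lambda$ so that $\lambda(c_{l})=\lambda(g)$ for all $l$. Each difference $c_{l}-c_{l+1}$ is a symbol killed by $\lambda$, and we apply Step 1 to these symbols in turn.

\smallskip
\emph{Step 3: any class $y$ with $p\mid\lambda(y)$ becomes divisible by $p$ in some extension.} Write $y$ as a sum of symbols $g_{j}$. Step 1 lets us discard those with $p\mid\lambda(g_{j})$. If any remain, put $u_{j}=\lambda(g_{j})/\lambda(g_{1})$. The class $u_{j}g_{1}$ is a symbol, so by Step 2 we may assume that $g_{j}\equiv u_{j}g_{1}$ modulo $p$ for all $j$. Then $y\equiv(\sum u_{j})g_{1}$ modulo $p$, and $\sum u_{j}=\lambda(y)/\lambda(g_{1})$ is divisible by $p$.

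\smallskip
Finally, let $\lambda(y)=0$. Suppose that $0\leq j<e$ and that, in some extension, $y=p^{j}y_{j}$ with $\lambda(y_{j})\in p^{e-j}\Z/n$. This holds for $j=0$. By Step 3 we may write $y_{j}=py_{j+1}$, and then $\lambda(y_{j+1})\in p^{e-j-1}\Z/n$. After $e$ steps, $y=p^{e}y_{e}=0$.
\end{proof}

\section{Differentials of the even cohomology ring}\label{secdiff}

For a commutative ring $\cA$, let $\mathrm{d}\colon\cA\to\Omega_{\cA}$ be the universal derivation. We apply this to the ring $H^{\ev}(K)=\bigoplus_{m}H^{2m}(K)$.

\begin{lemma}\label{differential}
Let $V\to H^{1}(K)$ be a homomorphism such that the induced map $\Lambda^{*}V\to H^{*}(K)$ kills $2R$. Let $d\geq3$ and $t_{1},\ldots,t_{2d-3}\in H^{1}(K)$. Then
\[2\,\mathrm{d}(ft_{1}\cdots t_{2d-3})\in s\,\Omega_{H^{\ev}(K)}.\]
\end{lemma}

\begin{proof}
Let $a_{1},\ldots,a_{6}\in H^{1}(K)$. For $i\neq j$, choose an even permutation $(i,j,k_{1},\ldots,k_{4})$ of $(1,\ldots,6)$ and put
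\[e_{ij}=a_{k_{1}}a_{k_{2}}a_{k_{3}}a_{k_{4}}\,\mathrm{d}(a_{i}a_{j}).\]
This does not depend on the choice, and $e_{ij}=e_{ji}$. By the Leibniz rule, $\mathrm{d}(a_{1}\cdots a_{6})$ is the sum of the $e_{ij}$ over the three pairs of any partition of $\{1,\ldots,6\}$ into pairs. Hence $e_{ij}+e_{kl}=e_{ik}+e_{jl}$ for distinct $i,j,k,l$, and so
\[\mathrm{d}(a_{1}\cdots a_{6})=e_{14}+e_{25}+e_{36}=e_{14}+e_{24}+e_{34}+2e_{56}-e_{46}-e_{45}.\]
Take $(a_{4},a_{5},a_{6})=(t_{1},t_{2},t_{3})$ and sum over the terms $a_{1}a_{2}a_{3}$ of $f$. We obtain
\begin{align*}
\mathrm{d}(ft_{1}t_{2}t_{3})={}&\sum_{i=0}^{6}f_{i}t_{2}t_{3}\,\mathrm{d}(x_{i}t_{1})\\
&+2ft_{1}\,\mathrm{d}(t_{2}t_{3})+ft_{2}\,\mathrm{d}(t_{1}t_{3})-ft_{3}\,\mathrm{d}(t_{1}t_{2}).
\end{align*}
In $H^{\ev}(K)$ we have $2f_{0}=6s$ and $2f_{i}=0$ for $i\geq1$. By (\ref{fs}), we also have $2ft_{l}=2s\cdot x_{0}t_{l}$. This proves the case $d=3$. The general case follows from the Leibniz rule, since $2ft_{1}t_{2}t_{3}$ is a multiple of $s$.
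\end{proof}

\begin{proposition}\label{field}
For every $d\geq3$ there are a field $L$ and symbols $s_{1},\ldots,s_{d}\in H^{2}(L)$ such that $h=s_{1}\cdots s_{d}$ has order $n$ and
\[64\,\mathrm{d}h\in s_{i}\,\Omega_{H^{\ev}(L)}\qquad\text{for all }1\leq i\leq d.\]
\end{proposition}

\begin{proof}
Let $K_{0}=\C(B\Gamma^{d})$. Let $s_{i}\in H^{2}(K_{0})$ and $f^{(i)}\in H^{3}(K_{0})$ be the classes $s$ and $f$ coming from the $i$-th factor of $\Gamma^{d}$. By (c), every relation among these classes holds for all $\Gamma^{d}$-torsors over fields.

Take the torsor induced from the generic torsor of the $i$-th factor. Lemma \ref{trivector}(1) shows that $kf^{(i)}=0$ implies $32k=0$. Next take the torsor induced from the subgroup $(\Z/n)^{2d}$ given by Lemma \ref{trivector}(2), defined by the $n$-th roots of $2d$ independent variables. There $h$ becomes the symbol of these variables. So $h$ has order $n$ in $H^{2d}(K_{0})$.

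Let $K$ be obtained from $K_{0}$ by adjoining independent variables $t_{i,l}$ for $1\leq i\leq d$ and $1\leq l\leq 2d-3$. Put
\[F_{i}=f^{(i)}\,(t_{i,1},\ldots,t_{i,2d-3})\in H^{2d}(K).\]
The classes $h,F_{1},\ldots,F_{d}$ lie in distinct summands of (\ref{variables}). By the statements on orders just proved, there is a homomorphism $\lambda\colon H^{2d}(K)\to\Z/n$ with $\lambda(h)=1$ and $\lambda(F_{i})=32$ for all $i$.

Applying Proposition \ref{glue} $d$ times, we get an extension $(L,\lambda)$ in which $F_{i}=32h$ for all $i$. As $\lambda(h)=1$, the class $h$ still has order $n$. Lemma \ref{differential} over $L$ gives $64\,\mathrm{d}h=2\,\mathrm{d}F_{i}\in s_{i}\,\Omega_{H^{\ev}(L)}$.
\end{proof}

We now show that these relations follow from finitely many linear relations between symbols of degree $2$. For a finite set $S\subseteq H^{2}(L)$ of symbols, let $M_{S}$ be the subgroup it generates, and put
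\[\cA_{S}=\Sym_{\Z/n}(M_{S})\big/\big(\alpha\beta\ \big|\ \alpha,\ \beta,\ \alpha+\beta\in S\big).\]

\begin{corollary}\label{finite}
There is a finite set $S\subseteq H^{2}(L)$ of symbols, containing $s_{1},\ldots,s_{d}$, such that
\[64\,\mathrm{d}(s_{1}\cdots s_{d})\in s_{i}\,\Omega_{\cA_{S}}\qquad\text{for all }1\leq i\leq d.\]
\end{corollary}

\begin{proof}
Let $\cA$ be the filtered colimit of the rings $\cA_{S}$. The map
\[(L^{\times})^{2m}\to\cA,\qquad (a_{1},\ldots,a_{2m})\mapsto(a_{1},a_{2})(a_{3},a_{4})\cdots(a_{2m-1},a_{2m})\]
is multilinear. It is alternating, because $(a,a)=0$ and because the identity $(a,b)+(a,c)=(a,bc)$ gives $(a,b)(a,c)=0$ in $\cA$. It vanishes when $a_{1}+a_{2}=1$, and therefore whenever two of the arguments have sum $1$.

By (a), these maps define a ring homomorphism $H^{\ev}(L)\to\cA$ that is the identity on $H^{2}(L)$. So the relations of Proposition \ref{field} hold in $\Omega_{\cA}$. Since $\Omega_{\cA}$ is the filtered colimit of the modules $\Omega_{\cA_{S}}$, they hold for some finite $S$.
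\end{proof}

\section{Residues of invariants of $(\gSL_{n})^{S}/\gmu$}\label{secres}

Let $S$ be as in Corollary \ref{finite}, and let $C$ be the kernel of the surjection $(\Z/n)^{S}\to M_{S}$. Define
\[\gmu=\Big\{(\zeta_{s})\in(\gmu_{n})^{S}\ \Big|\ \prod_{s\in S}\zeta_{s}^{c_{s}}=1\text{ for all }c\in C\Big\},\qquad G=(\gSL_{n})^{S}/\gmu.\]
The center of $G$ has character group $C$, and the adjoint group is $(\gPGL_{n})^{S}$. Thus a $G$-torsor over $K$ determines a family $(A_{s})_{s\in S}$ of central simple $K$-algebras of degree $n$. By the exact cohomology sequence, the families that occur are exactly those with
\begin{equation}\label{relations}
\sum_{s\in S}c_{s}[A_{s}]=0\quad\text{in }H^{2}(K)\subseteq\Br(K)\qquad\text{for all }c\in C.
\end{equation}
We consider the invariant of $G$ of degree $2d$ given by
\[\eta=[A_{s_{1}}]\cdots[A_{s_{d}}].\]
It vanishes on the trivial torsor. Let $\overline{H}^{*}(K)$ be the quotient of $H^{*}(K)$ by the ideal of elements killed by $2$. For odd $p$ this is just $H^{*}(K)$.

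\begin{lemma}\label{ringhom}
For every $G$-torsor over $K$, the assignment $s\mapsto[A_{s}]$ defines a ring homomorphism $\Phi\colon\cA_{S}\to\overline{H}^{\ev}(K)$.
\end{lemma}

\begin{proof}
First, $[A]^{2}=0$ in $H^{4}(K)$ for every central simple algebra $A$ of degree $n$. Indeed, $\Br(K)$ is divisible by (a), so $[A]=n\gamma$ for some $\gamma\in\Br(K)$. Let $E\subseteq A$ be a maximal \'etale subalgebra. Then $n\gamma_{E}=0$, so $\gamma_{E}\in H^{2}(E)$, and its corestriction is $[A]$. The projection formula gives $[A]^{2}=\operatorname{cor}_{E/K}(\gamma_{E}\,[A]_{E})=0$.

By (\ref{relations}), the assignment extends to a homomorphism $M_{S}\to H^{2}(K)$. If $\alpha,\beta,\alpha+\beta\in S$, then
\[2[A_{\alpha}][A_{\beta}]=[A_{\alpha+\beta}]^{2}-[A_{\alpha}]^{2}-[A_{\beta}]^{2}=0.\qedhere\]
\end{proof}

\begin{proposition}\label{unramified}
The invariant $2^{7}p^{\lfloor 2e/3\rfloor}\eta$ is unramified.
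\end{proposition}

\begin{proof}
Fix a $G$-torsor over a field $K$ with a discrete valuation over $\C$. Let $\kappa$ be the residue field and let $\pi$ be any uniformizer. Let $r=p^{j}$ be the largest order of the residues $\partial[A_{s_{i}}]\in H^{1}(\kappa)$ for $1\leq i\leq d$. By (\ref{leibniz}),
\begin{equation}\label{firstbound}
p^{j}\,\partial\eta=0.
\end{equation}

Choose $i$ such that $\chi=\partial[A_{s_{i}}]$ has order $r$. Put $\alpha_{0}=\spe_{\pi}[A_{s_{i}}]$ and $q=n/r$. We regard $\overline{H}^{*}(\kappa)$ as an $\cA_{S}$-module through $\spe_{\pi}\circ\,\Phi$. By (\ref{leibniz}), the map $\partial\circ\Phi$ is a derivation of $\cA_{S}$ with values in this module. Corollary \ref{finite} therefore gives $64\,\partial\eta\in\alpha_{0}\overline{H}^{*}(\kappa)$, and hence
\begin{equation}\label{divisible}
2^{7}\,\partial\eta\in\alpha_{0}\,H^{*}(\kappa).
\end{equation}

Let $\kappa(\chi)/\kappa$ be the cyclic extension of degree $r$ defined by $\chi$. By Witt's formula \cite[Theorem 5.15]{JW}, the index of $A_{s_{i}}$ over the completion of $K$ is $r\cdot\ind(\alpha_{0})_{\kappa(\chi)}$. This number divides $n$, so $q\alpha_{0}$ is split by $\kappa(\chi)$. Thus
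\[q\alpha_{0}=(b)\,\chi\qquad\text{for some }b\in\kappa^{\times}.\]
In particular $q\,(b)\,\alpha_{0}=0$, and (\ref{divisible}) gives $2^{7}q\,(b)\,\partial\eta=0$. On the other hand, write $\eta=[A_{s_{i}}]\,\theta$. By (\ref{leibniz}),
\[q\,(b)\,\partial\eta=q\,(b)\,\chi\,\spe_{\pi}(\theta)+q\,(b)\,\alpha_{0}\,\partial\theta=q^{2}\spe_{\pi}(\eta).\]
Therefore $2^{7}q^{2}\spe_{\pi}(\eta)=0$.

The same argument applies to the rational function field $K(u)$ with the Gauss valuation. Its residue field is $\kappa(u)$, and the value of $r$ is unchanged. Both $\pi$ and $\pi u$ are uniformizers there, and
\[\spe_{\pi}(\eta)-\spe_{\pi u}(\eta)=(u)\,\partial\eta.\]
So $2^{7}q^{2}(u)\,\partial\eta=0$ in $H^{*}(\kappa(u))$. By (\ref{variables}),
\begin{equation}\label{secondbound}
2^{7}p^{2(e-j)}\,\partial\eta=0.
\end{equation}
Since $\min(j,2(e-j))\leq\lfloor2e/3\rfloor$, the result follows from (\ref{firstbound}) and (\ref{secondbound}).
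\end{proof}

\section{Proof of theorem}\label{secproof}

(1) Let $n=p^{e}$, and let $L$, $S$, $G$ and $\eta$ be as above. Each $s\in S$ is the class of a symbol algebra of degree $n$ over $L$. These algebras satisfy (\ref{relations}) by the definition of $C$, so they come from a $G$-torsor over $L$. The value of $\eta$ on this torsor is $h$, which has order $n$ by Proposition \ref{field}.

By (c) and (a), the generic value of $\eta$ has order $n$ in $H^{2d}(\C(BG),\Q/\Z)$. By Proposition \ref{unramified}, its multiple by $2^{7}p^{\lfloor2e/3\rfloor}$ lies in $H^{2d}_{\nr}(BG)$. As $e-\lfloor2e/3\rfloor=\lceil e/3\rceil$, this multiple has the stated order.

\smallskip
(2) Write the given abelian group as a sum of cyclic groups of prime power orders $q_{1},\ldots,q_{k}$. By (1), for each $i$ there is a semisimple group $G_{i}$ of type $A$ with an unramified invariant of degree $2d$ and order $q_{i}$ that vanishes on the trivial torsor. Pull these invariants back to $G=G_{1}\times\cdots\times G_{k}$, with values in $\Q/\Z$-cohomology. They remain unramified. Evaluation on torsors induced from a single factor shows that the cyclic groups they generate form a direct sum. \qed

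\begin{corollary}
For every integer $q\geq2$ there is a split semisimple group $G$ of type $A$ with the following properties.
\begin{enumerate}
\item The space $BG$ is not retract rational over any field of characteristic $0$.
\item Every finite extension of $\C(BG)$ that is rational over $\C$ has degree divisible by $q$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $G$ such that $H^{6}_{\nr}(BG)$ has an element of order $q$, and take its split form over $\Q$. Suppose that $BG$ is retract rational over some field of characteristic $0$. Then it is retract rational over a finitely generated subfield, and hence over $\C$, which is impossible. This proves (1).

An unramified class of positive degree vanishes over every finite extension of $\C(BG)$ that is rational over $\C$. So (2) follows by restriction and corestriction.
\end{proof}

\section{Polynomial invariants of degree $4$}\label{secfour}

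For $n=p$ odd, the unramified invariant constructed above is a product of three invariants of degree $2$ when $d=3$. Linear combinations of such invariants give nothing, by Bogomolov's theorem. We now show that quadratic polynomials give nothing either.

\begin{proposition}\label{degfour}
Let $p$ be an odd prime and let $G=(\gSL_{p})^{N}/\gmu$ for any central subgroup $\gmu$. Let $(P_{ij})$ be a symmetric matrix over $\F_{p}$. If the invariant $\sum_{i,j}P_{ij}[A_{i}][A_{j}]$ of $G$ is unramified, then it is zero.
\end{proposition}

\begin{proof}
Let $C\subseteq\F_{p}^{N}$ be the character group of the center of $G$. Let $m_{1},\ldots,m_{N}$ be the images of the standard basis in $M=\F_{p}^{N}/C$. Assume that the invariant is nonzero. Since $[A_{i}]^{2}=0$, the element $\sum P_{ij}m_{i}m_{j}\in\Sym^{2}M$ is not a linear combination of the squares $m_{i}^{2}$. So there is a symmetric bilinear form $B$ on $M$ such that
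\[B(m_{i},m_{i})=0\ \text{ for all }i,\qquad\sum_{i,j}P_{ij}B(m_{i},m_{j})\neq0.\]

Apply Proposition \ref{realize} with $n=p$ to
\[V=M\oplus\langle y_{1},\ldots,y_{N}\rangle,\qquad R=\Big\{\sum_{j}c_{j}\,m_{j}\wedge y_{j}\ \Big|\ c\in C\Big\},\]
where the $y_{j}$ are new basis vectors. We get a field $K$ and a homomorphism $\Lambda^{*}V\to H^{*}(K)$ that kills $R$ and has kernel $R\wedge V$ in degree $3$. Over $K(t)$, the symbols $m_{j}\cup(y_{j}+(t))$ satisfy the relations given by $C$, so they come from a $G$-torsor. At $t=0$, the value of the invariant on this torsor has residue $-2y$, where
\[y=\sum_{i,j}P_{ij}\,m_{i}\wedge m_{j}\wedge y_{j}.\]
It remains to check that $y\notin R\wedge V$.

As $B(m_{j},m_{j})=0$, there is an alternating form $\omega_{j}$ on $M$ such that $\omega_{j}(m,m_{j})=B(m,m_{j})$ for all $m\in M$. Define a linear form $w$ on $\Lambda^{3}V$ by
\[w(m\wedge m'\wedge y_{j})=\omega_{j}(m,m'),\]
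and let it vanish on the components of degree $0$, $2$ or $3$ in the $y_{j}$. For $c\in C$ and $m\in M$ we have
\[w\Big(m\wedge\sum_{j}c_{j}\,m_{j}\wedge y_{j}\Big)=B\Big(m,\sum_{j}c_{j}m_{j}\Big)=0.\]
Hence $w(R\wedge V)=0$, while $w(y)=\sum P_{ij}B(m_{i},m_{j})\neq0$. So the invariant is ramified.
\end{proof}

\end{document}
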